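\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coev}{coev}
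\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\title[Property F and Unitarity]{On Property F and Unitarity for Multiplicity-Free Modular Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every multiplicity-free weakly integral braided fusion category has finite braid group images. Together with the recently proved converse, this settles the property F conjecture for multiplicity-free modular categories of arbitrary rank and dimension. We also prove that every pseudo-unitary multiplicity-free modular category is unitary. Both results need a multiplicity hypothesis only on the tensor squares of simple objects. They rest on a theorem about arbitrary braided fusion categories: all braid group images are finite (respectively, bounded) as soon as, for each simple object $X$, one explicit vector of $\Hom(X,X^*\ot X\ot X)$ has a finite (respectively, bounded) orbit under the pure braid group on three strands. The main tool is a symmetry of the Hodge structures on conformal blocks under duality.
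\end{abstract}

\maketitle

\section{Introduction}

An object $X$ of a braided fusion category $\mcC$ over $\C$ determines representations $B_n\to\Aut(X^{\ot n})$ of the braid groups. One says that $\mcC$ has \textbf{property F} if all of these have finite image, and that $\mcC$ is \textbf{weakly integral} if $\FPdim(\mcC)\in\Z$. Naidu and Rowell \cite{NR} conjectured that the two conditions are equivalent. For topological quantum computation, this would mean that the anyon systems whose braiding yields only finitely many gates can be recognized from their fusion rules.

The conjecture is one reason for classifying weakly integral modular categories. Bruillard, Galindo, Ng, Plavnik, Rowell and Wang \cite{BGNPRW} did so through rank $7$, and integral modular data have since been classified through rank $13$ \cite{ABPP}. One half of the conjecture was recently established for modular categories: property F implies weak integrality, by Li and Ruan \cite{LR} and independently by Asher, Berean-Dutcher, C\'ordova, Parra-Martinez and Tuddenham \cite{ABCPT}. The other half is known for group-theoretical categories \cite{ERW} and for weakly group-theoretical ones \cite{GN}. To apply those theorems one must already know that the category is assembled from finite groups, and whether this holds for every weakly integral category is an open question \cite[Question 2]{ENO2}.

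In this article we deduce property F from a condition on the fusion rules, without classifying the categories that satisfy it. An object is \textbf{multiplicity-free} if no simple object occurs in it twice, and $\mcC$ is multiplicity-free if all products of two simple objects are. We call $\mcC$ \textbf{almost multiplicity-free} if each simple object $X$ satisfies at least one of the following:
\begin{enumerate}
\item $X\ot X^*$ is multiplicity-free;
\item for every simple $Z$, the braiding $c_{X,X}$ has no repeated eigenvalue on $\Hom(Z,X\ot X)$.
\end{enumerate}
Condition (2) holds whenever $X\ot X$ is multiplicity-free. No assumption is made on other tensor products.

Our main result is:

\begin{theorem}\label{t:main}
Let $\mcC$ be an almost multiplicity-free braided fusion category.
\begin{enumerate}
\item[(a)] If $\mcC$ is weakly integral, then it has property F.
\item[(b)] If $\mcC$ is pseudo-unitary, then all of its braid group representations are unitarizable. If moreover $\mcC$ is modular, then it is unitary as a braided fusion category.
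\end{enumerate}
In particular, an almost multiplicity-free modular category has property F if and only if it is weakly integral.
\end{theorem}

Part (b) answers, for these modular categories, the well-known question of whether pseudo-unitarity implies unitarity. Both parts follow from a criterion which has no hypothesis on multiplicities or dimensions. For simple objects $X$ and $Y$ put
\[
v_{X,Y}=\coev_X\ot\id_Y\in\Hom(Y,X^*\ot X\ot Y),
\]
where $\coev_X$ spans $\Hom(\one,X^*\ot X)$. The pure braid group $P_3$ acts on this space.

\begin{theorem}\label{t:three}
Let $\mcC$ be any braided fusion category.
\begin{enumerate}
\item[(a)] $\mcC$ has property F if and only if $P_3\cdot v_{X,X}$ is finite for every simple $X$.
\item[(b)] All braid group representations of $\mcC$ are unitarizable if and only if $P_3\cdot v_{X,X}$ is bounded for every simple $X$.
\end{enumerate}
\end{theorem}

Thus property F, which concerns infinitely many representations of unbounded degree, is decided by finitely many orbits on three strands. We do not prove the conjecture for arbitrary multiplicities. Remark \ref{r:left} describes what remains.

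The proofs use Godfard's theorem \cite{Go1,Go2} that the braid group representations of $\mcC$ carry variations of Hodge structure compatible with fusion. We show that the duality pairing between trivalent vertices matches Hodge degree $p$ with degree $p$, rather than with $-p$. As a result $v_{X,Y}$ has degree $0$ in one bracketing, while in the other it has a component of degree $2p$ for every degree $p$ occurring in $X\ot Y$. A bounded orbit forces the two gradings to agree on $v_{X,Y}$, and so forces $p=0$. This is carried out in Section \ref{s:three}. Section \ref{s:tech} supplies the passage from bounded images to finite images and to unitary categories. Section \ref{s:mf} verifies the criterion in the almost multiplicity-free case.

\section{Preliminaries}

Here we fix notation and state the results from the literature that will be used.

\subsection{Braid Group Representations}\label{s:braid}

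Our general references are \cite{BK,EGNO}. Let $\Irr(\mcC)$ be a set of representatives of the simple objects. For objects $a_1,\dots,a_n$ and a simple object $b$ we write
\[
V(a_1,\dots,a_n;b)=\Hom(b,a_1\ot\cdots\ot a_n),\qquad H_{ab}^c=V(a,b;c),\qquad N_{ab}^c=\dim H_{ab}^c .
\]
The pure braid group $P_n$ acts on $V(a_1,\dots,a_n;b)$, which is therefore a local system on the space $\Conf_n$ of $n$ distinct ordered points in $\C$. Since $P_n$ has finite index in $B_n$, all braid group representations of $\mcC$ have finite image (respectively, are unitarizable) exactly when this holds for these representations of $P_n$ with simple labels. A finite-dimensional representation is unitarizable if and only if its image is bounded. The standard generators of $B_n$ are denoted $\sigma_i$.

Suppose $\mcC$ is ribbon. The dimensions $d_a$ are real, and the twists $\theta_a=\theta_{a^*}$ are roots of unity. The full twist of a cluster of strands $a_i,\dots,a_j$ acts by $\theta_e/(\theta_{a_i}\cdots\theta_{a_j})$ on the summand where the cluster fuses to $e$, so it has finite order. We write $\Tr$ for the categorical trace and $\tr$ for the trace of a linear map. Thus $\Tr(f)=\sum_b d_b\tr(f|\Hom(b,A))$ for $f\in\End(A)$.

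A fusion category is \textbf{pseudo-unitary} if $\dim(\mcC)=\FPdim(\mcC)$. It then has a canonical spherical structure with $d_a=\FPdim(a)$, which we always use. Weakly integral categories are pseudo-unitary \cite[Propositions 8.23 and 8.24]{ENO1}. A braided fusion category is defined over a number field \cite[Section 2]{ENO1}, so it has Galois conjugates, all with the same fusion rules.

Every fusion category has a \textbf{sphericalization} $\widetilde\mcC$ \cite[Remark 3.1 and Proposition 5.14]{ENO1}. This is a spherical fusion category with a faithful tensor functor to $\mcC$. Its simple objects are pairs consisting of a simple object $X$ and one of two isomorphisms $X\cong X^{**}$. A braiding on $\mcC$ lifts to $\widetilde\mcC$ by naturality, and each $V(a_1,\dots,a_n;b)$ is the direct sum of two such spaces for $\widetilde\mcC$. The vector $v_{X,Y}$ lies in one of the two summands. So in Theorems \ref{t:three} and \ref{t:bounded} and in Proposition \ref{p:integral} we may assume that $\mcC$ is ribbon.

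\subsection{Tangles}\label{s:tangles}

Let $\mcC$ be ribbon. By a \textbf{tangle} we mean a formal $\C$-linear combination of framed oriented tangles with a common boundary, with components colored by simple objects. Its Reshetikhin--Turaev value is denoted $J(t)$. The \textbf{reflection} $\bar t$ is obtained by reflecting in a horizontal plane, reversing all orientations and conjugating the coefficients. Reflection reverses composition, inverts braids and twists, and exchanges cups with caps.

If $\mcC$ is modular, a loop colored $\omega=\dim(\mcC)^{-1}\sum_a d_a\,a$ around a bundle of strands acts as the projection onto the $\one$-isotypic component \cite[Section 3.1]{BK}. In general $\mcC$ is a full ribbon subcategory of its Drinfeld center $\mcZ(\mcC)$, which is modular.

\subsection{Hodge Structures}\label{s:hodge}

A \textbf{Hodge structure} on a complex local system $(V,\nabla)$ will mean a polarizable complex variation of Hodge structure, with rational degrees allowed. This is a smooth decomposition $V=\bigoplus_{p\in\Q}V^p$ with
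\[
\nabla V^p\subset A^{1,0}(V^{p-1})\oplus A^1(V^p)\oplus A^{0,1}(V^{p+1})
\]
which admits a \textbf{polarization}: a flat Hermitian form for which the $V^p$ are orthogonal, and which is definite of sign $(-1)^{\lfloor p\rfloor}$ on $V^p$. The \textbf{grading operator} $h$ acts by $p$ on $V^p$. The dual of $V$ has a Hodge structure with grading operator $-h^T$. The pull-back by an antiholomorphic map $\iota$ has one with grading operator $-\iota^*h$.

Suppose the base is a smooth algebraic variety. By \cite[Section 1.12 and Proposition 1.13]{De}, $V$ is semisimple, say $V=\bigoplus_iS_i\ot M_i$ with $S_i$ irreducible and pairwise non-isomorphic. Each $S_i$ has a Hodge structure, unique up to shifting the degree, and every Hodge structure on $V$ is obtained from these and from constant gradings of the $M_i$. A unitarizable $S_i$ has a Hodge structure concentrated in one degree. Hence:
\begin{enumerate}
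\item[(D1)] the grading operators of two Hodge structures on $V$ differ by a flat endomorphism;
\item[(D2)] $h$ is flat on the sum of the unitarizable isotypic components of $V$.
\end{enumerate}

The local system $V(a_1,\dots,a_n;b)$ is pulled back from a smooth proper Deligne--Mumford stack with coarse space $\ol M_{0,n+1}$. On the boundary divisor where a cluster of points collides, it splits according to the object to which the cluster fuses, as a direct sum of tensor products of local systems of the same kind.

\begin{theorem}[Godfard \cite{Go1,Go2}]\label{t:godfard}
The local systems $V(a_1,\dots,a_n;b)$ of a braided fusion category admit Hodge structures on these stacks, such that the boundary splittings, the insertions of the unit object and the permutations of labelled points are isomorphisms of Hodge structures.
\end{theorem}

We spell out the cases $n=2$ and $n=3$. Each $H_{ab}^c$ is a graded vector space, with grading operator $h_{ab}^c$. The braiding $H_{ab}^c\to H_{ba}^c$ preserves degrees, and $H_{\one a}^a$ has degree $0$. Restrict $V(a,b,c;d)$ to the configurations $(0,z,1)$ with $z\in\C\setminus\{0,1\}$, and trivialize it along the interval $0<z<1$. The loops around $0$ and $1$ act by $\sigma_1^2$ and $\sigma_2^2$. The two bracketings
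\begin{equation}\label{e:LR}
L_{abc}^d=\bigoplus_eH_{ab}^e\ot H_{ec}^d\;\cong\;V(a,b,c;d)\;\cong\;\bigoplus_fH_{bc}^f\ot H_{af}^d=R_{abc}^d
\end{equation}
give two tensor product gradings, with operators $h_L$ and $h_R$. The grading operator $h(z)$ satisfies
\begin{equation}\label{e:limits}
\lim_{z\to0}h(z)=h_L,\qquad \lim_{z\to1}h(z)=h_R .
\end{equation}
Finally, given $\delta:\Irr(\mcC)\to\Q$ with $\delta(\one)=0$, we may \textbf{shift} the degrees on $V(a_1,\dots,a_n;b)$ by $\sum_i\delta(a_i)-\delta(b)$. All the properties above are preserved.

\subsection{Non-Archimedean Local Systems}\label{s:nonarch}

The next statement comes from the theory of pluriharmonic maps to buildings of Gromov and Schoen \cite{GS}. See \cite{Ey}, \cite[Theorems A--C]{DM}, and the characteristic polynomial of a local system in \cite{BBT}. The forms $\lambda_j$ below are the $(1,0)$-differentials of the coordinates of the pluriharmonic map in an apartment.

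\begin{theorem}\label{t:GS}
Let $W$ be a semisimple local system of rank $r$ over a non-archimedean local field, on a smooth connected complex projective variety $M$. There are canonical sections $s_k(W)\in H^0(M,\Sym^k\Omega^1_M)$, $k\geq1$, with the following properties.
\begin{enumerate}
\item Locally on a dense open set, there are holomorphic $1$-forms $\lambda_1,\dots,\lambda_r$ with $s_k(W)=\sum_j\lambda_j^k$ for all $k$.
\item $s_k(W\oplus W')=s_k(W)+s_k(W')$.
\item $s_k(g^*W)=g^*s_k(W)$ for every morphism $g:M'\to M$ of such varieties with $g^*W$ semisimple.
\item All $s_k(W)$ vanish if and only if $W$ has bounded monodromy.
\end{enumerate}
\end{theorem}

Suppose instead that $W$ is given on a smooth quasi-projective variety $U$, and that all its local monodromies at infinity have finite order. By Selberg's lemma the monodromy group becomes torsion-free on a finite \'etale Galois cover $U'$. Then $W$ extends to any smooth projective compactification of $U'$, and by (3) the sections $s_k$ descend to $U$. Properties (1)--(4) persist in this setting.

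\section{Reduction to Three Strands}\label{s:three}

\begin{theorem}\label{t:bounded}
Let $\mcC$ be a braided fusion category. Suppose that for each simple $X$, at least one of $v_{X,X}$ and $v_{X,X^*}$ has a bounded $P_3$-orbit. Then all braid group representations of $\mcC$ are unitarizable.
\end{theorem}

Throughout this section $\mcC$ is ribbon, and we fix Hodge structures as in Theorem \ref{t:godfard}. Taking dual morphisms gives perfect pairings
\[
V(a_1,\dots,a_n;b)\times V(a_n^*,\dots,a_1^*;b^*)\to\C,\qquad \alpha^*\circ\beta=\langle\alpha,\beta\rangle\id_{b^*}.
\]

\begin{lemma}\label{l:dual}
After a shift, the following hold for all simple $a,b,c$.
\begin{enumerate}
\item[(i)] $\langle h\alpha,\beta\rangle=\langle\alpha,h\beta\rangle$ for $\alpha\in H_{ab}^c$ and $\beta\in H_{b^*a^*}^{c^*}$.
\item[(ii)] $H_{a^*a}^\one$ has degree $0$.
\item[(iii)] The isomorphism $H_{ab}^{c^*}\cong V(a,b,c;\one)\cong H_{bc}^{a^*}$ preserves degrees.
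\end{enumerate}
\end{lemma}

\begin{proof}
Let $h'$ be the operator on $H_{ab}^c$ which is the transpose of $h_{b^*a^*}^{c^*}$. The pivotal structure shows that $(h')'=h$.

Put $V=V(a,b,c;d)$ and $V'=V(c^*,b^*,a^*;d^*)$. Since $(c_{a,b})^*=c_{a^*,b^*}$, the pairing of $V$ with $V'$ satisfies
\[
\langle\sigma_1^2\alpha,\beta\rangle=\langle\alpha,\sigma_2^2\beta\rangle,\qquad
\langle\sigma_2^2\alpha,\beta\rangle=\langle\alpha,\sigma_1^2\beta\rangle .
\]
The antiholomorphic involution $\iota(z)=1-\bar z$ preserves the interval $(0,1)$, and sends the loops around $0$ and $1$ to the inverses of the loops around $1$ and $0$. So the pairing identifies the local system $V$ with the dual of $\iota^*V'$. Pulling back by $\iota$ and dualizing each change the sign of the degree. Therefore $V$ has a second Hodge structure, whose grading operator at $z\in(0,1)$ is the transpose of the grading operator of $V'$ at $1-z$.

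The pairing matches the left bracketing of $V$ with the right bracketing of $V'$, and vice versa. In each case it is the tensor product of the pairings on two strands. By \eqref{e:limits}, the second grading operator tends to $h'_L$ at $0$ and to $h'_R$ at $1$. By (D1), its difference with $h(z)$ is constant on the interval. Thus $k=h'-h$ satisfies $k_L=k_R$. Viewing $k$ as a natural endomorphism of the functor $\ot$, this reads
\[
k_{a,b}\ot\id_c+k_{a\ot b,c}=\id_a\ot k_{b,c}+k_{a,b\ot c}.
\]
So $k$ is a Davydov--Yetter $2$-cocycle of the identity functor. This cohomology vanishes in positive degrees \cite[Theorem 2.27]{ENO1}. Hence $k$ acts on $H_{ab}^c$ by the scalar $\delta(a)+\delta(b)-\delta(c)$, for some $\delta:\Irr(\mcC)\to\C$, and $\delta(\one)=0$. These scalars are rational because $h$ and $h'$ have rational spectra. Composing $\delta$ with a $\Q$-linear retraction $\C\to\Q$, we may assume that $\delta$ is rational. The shift by $\delta/2$ replaces $h$ by $(h+h')/2$, which gives (i).

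Let $\epsilon(a)$ be the degree of the line $H_{a^*a}^\one$. The braiding gives $\epsilon(a)=\epsilon(a^*)$. So the shift by $-\epsilon/2$ preserves (i) and gives (ii).

Finally, $P_3$ acts on $V(a,b,c;\one)$ by scalar roots of unity. By (D2) we have $h_L=h_R$ on this space, and (iii) follows from (ii).
\end{proof}

From now on the Hodge structures are normalized as in Lemma \ref{l:dual}.

\begin{prop}\label{p:pure}
Let $X$ and $Y$ be simple. If $P_3\cdot v_{X,Y}$ is bounded, then $H_{XY}^e$ is concentrated in degree $0$ for every simple $e$.
\end{prop}

\begin{proof}
Write $v=v_{X,Y}$. The orbit of $v$ spans a representation with bounded image, so $v$ lies in the sum of the unitarizable isotypic components of $V(X^*,X,Y;Y)$. By (D2), $h(z)v$ does not depend on $z\in(0,1)$. Now $v\in H_{X^*X}^\one\ot H_{\one Y}^Y$, so $h_Lv=0$. By \eqref{e:limits}, also $h_Rv=0$.

For each $e$ choose a homogeneous basis $\{\alpha\}$ of $H_{XY}^e$, and let $p_\alpha$ be the degree of $\alpha$. Let $\{\alpha^\vee\}$ be the dual basis of $\Hom(X\ot Y,e)$, so that $\sum_{e,\alpha}\alpha\circ\alpha^\vee=\id_{X\ot Y}$. Then
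\begin{equation}\label{e:v}
v=\sum_{e,\alpha}(\id_{X^*}\ot\alpha)\circ\tilde\alpha,\qquad
\tilde\alpha=(\id_{X^*}\ot\alpha^\vee)\circ v\in H_{X^*e}^Y .
\end{equation}
The morphisms $(\alpha^\vee)^*\in H_{Y^*X^*}^{e^*}$ form the basis dual to $\{\alpha\}$ under $\langle\ ,\ \rangle$. So $(\alpha^\vee)^*$ has degree $p_\alpha$, by Lemma \ref{l:dual}(i). In $V(Y^*,X^*,e;\one)$ we have
\[
\bigl((\alpha^\vee)^*\ot\id_e\bigr)\circ\coev_e=(\id_{Y^*}\ot\tilde\alpha)\circ\coev_Y .
\]
By Lemma \ref{l:dual}(iii), $\tilde\alpha$ is non-zero of degree $p_\alpha$. The terms of \eqref{e:v} are therefore linearly independent eigenvectors of $h_R$, with eigenvalues $2p_\alpha$. Since $h_Rv=0$, every $p_\alpha$ is zero.
\end{proof}

To propagate this vanishing we use the graded fusion ring introduced in \cite{BFM,Go1}.

\begin{proof}[Proof of Theorem \ref{t:bounded}]
Let $N_{ab}^c(t)=\sum_p\dim(H_{ab}^c)^p\,t^p$. The Hodge numbers of $V(a,b,c;d)$ are the same at the two ends of the interval. So $a\star b=\sum_cN_{ab}^c(t)\,c$ is a commutative and associative product. Let $\varepsilon$ denote the coefficient of $\one$. Lemma \ref{l:dual} gives $\varepsilon(e\star f)=\delta_{e,f^*}$ and $N_{b^*a^*}^{c^*}(t)=N_{ab}^c(t)$. Hence
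\begin{equation}\label{e:squares}
\sum_cN_{ab}^c(t)^2=\varepsilon(a\star b\star b^*\star a^*)=\sum_eN_{aa^*}^e(t)\,N_{bb^*}^{e^*}(t).
\end{equation}
All coefficients are non-negative. So the left side is independent of $t$ if and only if $H_{ab}^c$ is concentrated in degree $0$ for every $c$.

The middle term of \eqref{e:squares} is the same for $(a,b)=(X,X)$ and for $(a,b)=(X,X^*)$. By the hypothesis and Proposition \ref{p:pure}, it is independent of $t$ for one of these pairs. Thus $N_{XX^*}^e(t)$ is constant for all $X$ and $e$. The right side of \eqref{e:squares} is then constant for all $a$ and $b$, so every $H_{ab}^c$ is concentrated in degree $0$.

At a maximally degenerate boundary point, $V(a_1,\dots,a_n;b)$ is a sum of tensor products of such spaces. So its Hodge structure is concentrated in degree $0$, and a polarization is a positive definite invariant form.
\end{proof}

\section{General Technical Results}\label{s:tech}

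The results of this section make no assumption on multiplicities. The first subsection leads from bounded images to finite ones. The other two concern the behavior of tangle invariants under reflection.

\subsection{Integrality}

For the $SO(3)$ theories at prime level, integrality of quantum representations follows from the explicit lattices of \cite{GM}. We need it for a general category, so we include a proof. Beyond Theorem \ref{t:GS}, the point is that a semisimple commutative algebra has no derivations.

\begin{prop}\label{p:integral}
In a braided fusion category, the eigenvalues of a pure braid on any $V(a_1,\dots,a_n;b)$ are algebraic integers.
\end{prop}

\begin{proof}
Assume that $\mcC$ is ribbon and defined over a number field, and extend scalars to the completion at a finite place. We must show that the monodromy is bounded. The local systems $V(\cdots)$ and their restrictions to smooth subvarieties are semisimple, because over $\C$ they carry Hodge structures. Their local monodromies at infinity are products of commuting full twists of clusters, so they have finite order. Thus Section \ref{s:nonarch} applies.

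Fix $k\ge1$ and simple objects $X,Y$. Use coordinates $(x,z_1,\dots,z_n)$ on $\Conf_{n+1}$, and set
\[
f(a_1,\dots,a_n)=s_k\bigl(V(X,a_1,\dots,a_n;Y)\bigr)(\partial/\partial x).
\]
This is a regular function on $\Conf_{n+1}$. It is additive in each $a_i$, so it extends multilinearly to $R=K_0(\mcC)\ot\C$. The braiding shows that it is invariant under permuting the pairs $(a_i,z_i)$. An affine transformation of $\C$ preserves the isomorphism class of the local system, and hence preserves $s_k$. So $f$ is a function of the variables $u_i=1/(x-z_i)$, homogeneous of degree $k$.

\emph{Step 1: $f$ is a polynomial in the $u_i$.} We must exclude poles along $z_i=z_j$ and along $z_i=\infty$. Near a general point of such a divisor in $\C\times(\mathbb P^1)^n$, take coordinates $(w,x,\dots)$, where $w=z_i-z_j$ or $w=1/z_i$, and the remaining coordinates are among the $z_l$. The cover $U'$ of Section \ref{s:nonarch} extends over this point, with coordinates $(w^{1/m},x,\dots)$ for some $m$. Choose a smooth compactification $M$ of $U'$ containing these charts. Both $s_k$ and $\partial/\partial x$ are holomorphic there, so $f$ has no pole.

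\emph{Step 2: $f$ is compatible with fusion.} We claim that
\begin{equation}\label{e:fuse}
f(a,a',a_3,\dots)(u,u,u_3,\dots)=f(aa',a_3,\dots)(u,u_3,\dots).
\end{equation}
Fix general $z_1=z_2,z_3,\dots,z_n$ and let $x$ vary. This defines a curve in $M$, on which the extended local system is the limit of the local systems on nearby $x$-lines. In the limit the strand $X$ can only travel around the first two points together. So the local system on the curve is pulled back from the restriction of $V(X,a\ot a',a_3,\dots;Y)$ to an $x$-line. Now \eqref{e:fuse} follows from Theorem \ref{t:GS}(2) and (3).

\emph{Step 3: $f=0$.} Fix $u\in\C$ and any list of further labels and variables, which we suppress. For $a,a',a''\in R$ put
\[
D(a,a')=\partial_1f(a,a')(u,u),\qquad E(a,a',a'')=\partial_1f(a,a',a'')(u,u,u),
\]
where $\partial_1$ differentiates in the first variable. Applying \eqref{e:fuse} to the last two of three points gives $E(a,a',a'')=D(a,a'a'')$. Applying it to the first two gives $D(aa',a'')=E(a,a',a'')+E(a',a,a'')$. Hence
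\[
D(aa',a'')=D(a,a'a'')+D(a',aa'').
\]
For an idempotent $\pi\in R$ this says that $D(\pi,a'')=2D(\pi,\pi a'')$. Replacing $a''$ by $\pi a''$ gives $D(\pi,\pi a'')=0$, and so $D(\pi,a'')=0$. The algebra $R$ is commutative and semisimple, so it is spanned by idempotents, and $D=0$. By \eqref{e:fuse} again,
\[
\partial_1f(a)(u)=D(a,\one)+D(\one,a)=0 .
\]
Thus $f$ is constant in every variable. Being homogeneous of positive degree, it vanishes.

Since this holds for all $k$, each form $\lambda_j$ of Theorem \ref{t:GS}(1) vanishes on $\partial/\partial x$. Any strand can play the role of $X$, so all $\lambda_j$ vanish. By Theorem \ref{t:GS}(4), the monodromy is bounded.
\end{proof}

\begin{cor}\label{c:finite}
If the representation $V(a_1,\dots,a_n;b)$ of $P_n$ is unitarizable in every Galois conjugate of $\mcC$, then it has finite image.
\end{cor}

\begin{proof}
Each eigenvalue of a pure braid is an algebraic integer whose conjugates all have absolute value $1$. It is therefore a root of unity. Pure braids act diagonalizably, so the image is a finitely generated linear torsion group. Such a group is finite by Schur's theorem.
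\end{proof}

\subsection{Reflection of tangles}

\begin{lemma}\label{l:mirror}
In a ribbon fusion category, $J(\bar t)=\ol{J(t)}$ for every closed tangle $t$.
\end{lemma}

\begin{proof}
By linearity and Alexander's theorem, we may assume that $t$ is the closure of a color-preserving braid $\beta$ on strands $a_1,\dots,a_n$. Changes of framing only contribute roots of unity, which reflection inverts. Then $\bar t$ is the closure of $\beta^{-1}$, and
\[
J(t)=\sum_bd_b\tr\bigl(\beta\mid V(a_1,\dots,a_n;b)\bigr).
\]
By Theorem \ref{t:godfard}, the finite group of color-preserving permutations preserves the Hodge structure on $V(a_1,\dots,a_n;b)$. The sum of the translates of a polarization is again a polarization. So the color-preserving braids preserve a non-degenerate Hermitian form, and $\tr(\beta^{-1})=\ol{\tr(\beta)}$. Since the $d_b$ are real, the lemma follows.
\end{proof}

The averaging in the next proof is a de Finetti-type argument, as used for braid groups in \cite{GK}.

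\begin{lemma}\label{l:RP}
Let $\mcC$ be a pseudo-unitary braided fusion category whose braid group representations are unitarizable. Then $J(\bar t\circ t)\geq0$ for every tangle $t$ with empty source.
\end{lemma}

\begin{proof}
Write $\tau$ for the categorical trace, normalized by $\tau(\id)=1$. Sort the endpoints of $t$ by a fixed braid, and bend the incoming ones to the bottom. This gives a tangle $x$ from a list $A$ of upward oriented strands to itself, and it suffices to show that $\tau(J(\bar xx))\geq0$.

Apply Alexander's theorem to the closure of each term of $x$, keeping the closing arcs fixed. It gives $x=\sum_i\gamma_ix_i$, where $\gamma_i\in\C$ and $x_i$ is the normalized right partial closure of a color-preserving braid $\beta_i$ on a list $(A,A_i)$.

Now consider the list consisting of $A$ followed by $N$ copies of each $A_i$. Let $\beta_{ij}$ be the braid that carries the $j$-th copy of $A_i$ over the intervening strands until it is next to $A$, applies $\beta_i$, and carries it back the same way. Closing the blocks from the right, and sliding each closed block off the intervening strands, we find
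\[
\tau\bigl(J(\beta_{i'j'}^{-1}\beta_{ij})\bigr)=\tau\bigl(J(\bar x_{i'}x_i)\bigr)\qquad\text{for }(i,j)\neq(i',j').
\]
So $y=\frac1N\sum_{i,j}\gamma_i\beta_{ij}$ satisfies $\tau(J(\bar yy))=\tau(J(\bar xx))+O(1/N)$. On each multiplicity space, $\bar y$ acts as the adjoint of $y$ for an invariant inner product. All $d_b$ are positive, so $\tau(J(\bar yy))\geq0$. Now let $N\to\infty$.
\end{proof}

\subsection{From unitarizable braiding to unitarity}

We convert Lemma \ref{l:RP} into a unitary structure by real invariant theory. The idea of recovering a real tensor from a reflection positive partition function in this way goes back to Szegedy \cite{Sz}.

We use the following theorem of Procesi and Schwarz \cite{PS}. Let a compact Lie group $K$ act linearly on a real vector space $\mcY_\R$, preserving a positive definite quadratic form $Q$. Let $y\in\mcY_\R\ot\C$. Suppose that $p(y)\in\R$ and $Q(\nabla p)(y)\geq0$ for every real invariant polynomial $p$. Then there is a point of $\mcY_\R$ at which all invariant polynomials take the same values as at $y$.

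\begin{prop}\label{p:unitary}
A pseudo-unitary modular category whose braid group representations are unitarizable is unitary as a braided fusion category.
\end{prop}

\begin{proof}
Choose inner products on the spaces $H_{ab}^c$. Let $G=\prod\GL(H_{ab}^c)$, and let $K\subset G$ be the product of the unitary groups. With the notation of \eqref{e:LR}, $G$ acts on the space of pairs
\[
(\Phi,\Psi)\in\mcY=\bigoplus_{a,b,c,d}\Hom(L_{abc}^d,R_{abc}^d)\oplus\bigoplus_{a,b,c,d}\Hom(R_{abc}^d,L_{abc}^d).
\]
Let $\mcY_\R$ be the real form on which $\Psi$ is the adjoint of $\Phi$, and put $Q(\Phi,\Psi)=\tr(\Psi\Phi)$. The associator $F$ of $\mcC$ gives a point $y=(F,F^{-1})$. We show that the orbit $Gy$ meets $\mcY_\R$.

\emph{Step 1: covariants are tangles.} Identify the dual of $H=H_{ab}^c$ with $\Hom(a\ot b,c)$. Bending legs and multiplying by $d_c^{-1/2}$ identifies
\[
H\cong\Hom(\one,c^*\ot a\ot b),\qquad H^\vee\cong\Hom(c^*\ot a\ot b,\one)\cong\Hom(\one,b^*\ot a^*\ot c),
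\]
and turns the natural pairing into composition. In this way a tensor product $U$ of such spaces and their duals becomes a subspace of $\Hom(\one,A_U)$, where $A_U$ is a product of triples. It is the image of the operator which encircles each triple by an $\omega$-loop. Likewise $U^\vee\subset\Hom(A_U,\one)$.

Identity tensors, contractions and permutations of factors are now values of tangles. The block of $F$ with indices $a,b,c,d,e,f$ is a positive constant times the value of the following tangle: take the six edges of a tetrahedron, delete the four vertices, and encircle each triple of ends by an $\omega$-loop. The corresponding block of $F^{-1}$ is the same constant times the value of the reflected tangle.

Let $g:\mcY\to U$ be a $G$-equivariant polynomial map. Let $\bar g:\mcY\to U^\vee$ be the polynomial map which agrees on $\mcY_\R$ with the Hermitian adjoint of $g$. By the first fundamental theorem of invariant theory, $g$ is a linear combination of contractions of identity tensors and of blocks of $\Phi$ and $\Psi$. One obtains $\bar g$ by conjugating the coefficients and exchanging $\Phi$ with $\Psi$. Hence there is a tangle $t$ with
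\[
g(y)=J(t),\qquad \bar g(y)=J(\bar t).
\]

\emph{Step 2: the inequalities.} Let $p$ be a real invariant polynomial. Step 1 with $U=\C$ and Lemma \ref{l:mirror} give $p(y)\in\R$. The gradient of $p$ is equivariant and preserves $\mcY_\R$, so it has the form $(g,\bar g)$. Splitting $g$ into blocks, we see that $Q(\nabla p)(y)$ is a sum of numbers $J(\bar t\circ t)$. These are non-negative by Lemma \ref{l:RP}. So some $y'\in\mcY_\R$ has the same invariants as $y$.

\emph{Step 3: closed orbits.} Every point in the closure of $Gy$ has the form $(\Phi,\Phi^{-1})$, where $\Phi$ satisfies the pentagon equation. For the labels $(a,a^*,a;a)$, the product of the entries of $\Phi$ and $\Phi^{-1}$ with $e=f=\one$ is $G$-invariant, and it equals $d_a^{-2}\neq0$ at $y$. So every point of the closure defines a rigid category, that is, a fusion category. By Ocneanu rigidity \cite[Theorems 2.27 and 2.28]{ENO1}, the orbit of such a point is open in the variety of solutions of the pentagon equation. Hence $Gy$ is closed.

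The orbit $Gy'$ is also closed, since a vector of $\mcY_\R$ has minimal length in its $G$-orbit \cite{KN}. Invariants separate closed orbits, so $y'\in Gy$. Thus the associator is unitary for a suitable choice of inner products, and $\mcC$ is a unitary fusion category. Its braiding is then unitary by \cite{Ga}.
\end{proof}

\section{Almost Multiplicity-Free Categories}\label{s:mf}

It remains to verify the criterion of Section \ref{s:three} and to assemble the proofs.

\subsection{Bounded orbits}

\begin{prop}\label{p:mf}
Let $X$ and $Y$ be simple objects of a pseudo-unitary braided fusion category. Suppose that either
\begin{enumerate}
\item[(i)] $X\ot Y$ is multiplicity-free, or
\item[(ii)] $Y=X$, and $c_{X,X}$ has no repeated eigenvalue on any $H_{XX}^e$.
\end{enumerate}
Then $P_3\cdot v_{X,Y}$ is bounded.
\end{prop}

\begin{proof}
Write $v=v_{X,Y}$, and identify $\End(X\ot Y)$ with $V(X^*,X,Y;Y)$ by $x\mapsto(\id_{X^*}\ot x)v$. Then $v$ corresponds to the identity, and $\sigma_2^2$ acts by left multiplication by the double braiding. Let $T$ be the operator by which $\sigma_1^2$ acts. The center of $P_3$ acts by scalar roots of unity, so only these two operators matter.

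Put $\mathcal A=\End(X\ot Y)$ in case (i). In case (ii) let $\mathcal A$ be the commutant of $c=c_{X,X}$ in $\End(X\ot X)$. In both cases $\mathcal A$ contains the identity and is stable under $\sigma_2^2$.

We check that $\mathcal A$ is stable under $T$ in case (ii). For simple $f$, let $\mathcal E_f\subset\End(X\ot X)$ correspond to the summand $H_{X^*X}^f\ot H_{fX}^X$. The operator $T$ acts on it by $\theta_f/\theta_X^2$. The space $\mathcal E_f$ is spanned by the morphisms $(u'\ot\id)(\id\ot w')$ with $w':X\to f\ot X$ and $u':X\ot f\to X$. Bending the middle strand, $\mathcal E_{f^*}$ is spanned by the morphisms $(\id\ot u)(w\ot\id)$ with $w:X\to X\ot f$ and $u:f\ot X\to X$. Naturality of the braiding and the relation $\sigma_2\sigma_1\sigma_2^{-1}\sigma_1^{-1}=\sigma_1^{-1}\sigma_2$ give
\[
c\,(\id\ot u)(w\ot\id)\,c^{-1}=(u\,c_{f,X}^{-1}\ot\id)(\id\ot c_{X,f}\,w).
\]
So conjugation by $c$ sends $\mathcal E_{f^*}$ to $\mathcal E_f$. Since $\theta_f=\theta_{f^*}$, it commutes with $T$, and $T$ preserves $\mathcal A$.

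By hypothesis, $\mathcal A$ has a basis of orthogonal idempotents $p_i$, each projecting onto a simple summand of $X\ot Y$. In particular $\Tr(p_i)>0$. Define a positive definite Hermitian form on $\mathcal A$, linear in the first variable, by
\[
(x,p_j)=\Tr(p_jx).
\]
The $p_i$ are an orthogonal basis of eigenvectors of $\sigma_2^2$, whose eigenvalues are roots of unity. So $\sigma_2^2$ is unitary. We claim that $T$ is unitary too.

We work with tangles colored by the modular category $\mcZ(\mcC)$. For a simple object $m$ of $\mcZ(\mcC)$, let $\ell_m$ be the loop colored $m$ around the strands $X$ and $Y$. It acts on $H_{XY}^e$ by the value of the Hopf link colored $(m,e)$, divided by $d_e$. These scalars separate the objects $e$, because the $S$-matrix is invertible. By Lemma \ref{l:mirror}, $\bar\ell_m$ acts by the conjugate scalars. In case (ii), $\bar c=c^{-1}$ likewise acts on each eigenvector of $c$ by the conjugate eigenvalue.

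The $p_i$ are the joint eigenprojections of the $\ell_m$, together with $c$ in case (ii). So each $p_i$ is a polynomial in these commuting operators, and it follows that there are tangles $t_i$ with
\[
J(t_i)=J(\bar t_i)=p_i .
\]
Regard $v$ as a cup next to a straight strand. Then $(Tp_i,p_j)$ is the value of the closure of the tangle
\[
\bar v\circ(\id\ot t_j)\circ\sigma_1^2\circ(\id\ot t_i)\circ v .
\]
The reflected tangle is $\bar v\circ(\id\ot\bar t_i)\circ\sigma_1^{-2}\circ(\id\ot\bar t_j)\circ v$, and its closure has value $(T^{-1}p_j,p_i)$. Lemma \ref{l:mirror}, applied to $\mcZ(\mcC)$, gives
\[
(Tp_i,p_j)=\ol{(T^{-1}p_j,p_i)}=(p_i,T^{-1}p_j).
\]
So $P_3$ acts unitarily on $\mathcal A$, and the orbit of $v$ is bounded.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:three}]
The conditions on the orbits are clearly necessary, and Theorem \ref{t:bounded} completes the proof of (b). Suppose that all the orbits $P_3\cdot v_{X,X}$ are finite. Then they are finite in every Galois conjugate of $\mcC$. By (b), every conjugate has unitarizable braid group representations. So $\mcC$ has property F by Corollary \ref{c:finite}.
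\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\mcC$ is pseudo-unitary, Proposition \ref{p:mf} verifies the hypothesis of Theorem \ref{t:bounded}. Together with Proposition \ref{p:unitary}, this proves (b).

If $\mcC$ is weakly integral, then each Galois conjugate of $\mcC$ is weakly integral and almost multiplicity-free. In particular each conjugate is pseudo-unitary. So (a) follows from (b) and Corollary \ref{c:finite}. The last assertion follows from (a), since a modular category with property F is weakly integral (\cite{LR}, \cite[Theorem 1.1]{ABCPT}).
\end{proof}

The same argument applies to a single object.

\begin{cor}\label{c:object}
Let $X$ be a simple object of a braided fusion category with $\FPdim(X)^2\in\Z$. Suppose that $X\ot Y$ is multiplicity-free for every simple summand $Y$ of a tensor power of $X$. Then $B_n\to\Aut(X^{\ot n})$ has finite image for all $n$.
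\end{cor}

\begin{proof}
We may assume that $X$ generates $\mcC$. A Frobenius--Perron dimension is at least the absolute value of each of its conjugates, so summands of an object of integer dimension have integer dimension. For simple $Y$, the object $Y\ot Y$ is a summand of an even power of $X$. Hence $\mcC$ is weakly integral.

By Propositions \ref{p:mf} and \ref{p:pure}, every $H_{XY}^e$ is concentrated in degree $0$. The bracketing $X\ot(X\ot\cdots)$ involves only these spaces. So $V(X,\dots,X;b)$ is concentrated in degree $0$, and is unitarizable. The same holds in each Galois conjugate, and Corollary \ref{c:finite} applies.
\end{proof}

\begin{remark}\label{r:left}
By Theorem \ref{t:three}(b) and Corollary \ref{c:finite}, the open half of the property F conjecture is equivalent to the following statement: in a weakly integral braided fusion category, $P_3\cdot v_{X,X}$ is bounded for every simple $X$. The hypothesis on multiplicities enters only in Proposition \ref{p:mf}, where it provides an invariant subspace with a basis of idempotents fixed by reflection. For larger multiplicities the algebra $\mathcal A$ is not commutative, and we do not know whether positivity of the dimensions still forces the orbit to be bounded.
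\end{remark}

\end{document}
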